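\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{rema}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\def\E{{\mathbb E}\,}
\def\P{{\mathbb P}}
\def\C{{\cal C}}
\def\S{{\cal S}}
\def\T{{\cal T}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\,\mathrm d}
\newcommand{\done}{\hfill\rule{6pt}{6pt}\medskip}

\title{Forest fires on non-amenable graphs\\ with ignition only at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the forest fire model in which vacant sites become occupied
at rate one and a cluster burns at the instant when it becomes
infinite. On the square lattice no such process exists. We prove that
it does exist on every non-amenable unimodular transitive graph, in
particular on regular trees of degree at least three and on all
non-amenable Cayley graphs. It can be started from the empty
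configuration or made stationary, and it arises as a limit of
Drossel--Schwabl models whose lightning rate tends to zero.

The stationary process is critical: its clusters are finite, but the
cluster of a given site has at least $K$ sites with probability at
least $c/K$. The time until the next burnout of a site has an
exponential tail, uniformly in the lightning rate.

We also obtain cluster size bounds on finite expanders, and a
criterion for convergence which applies to amenable graphs as well.
\end{abstract}

\section{Introduction and results}

Let $G=(V,E)$ be an infinite connected transitive graph of finite
degree $\Delta$, and fix a site $o\in V$. At time $t\ge0$ a site $x$
is either {\it vacant}, $\eta_t(x)=0$, or {\it occupied},
$\eta_t(x)=1$. We write $\C_t(x)$ for the occupied cluster of $x$,
which is empty if $x$ is vacant, and $\C_{t-}(x)$ for its cluster in
the configuration of left limits $\eta_{t-}$. Each site carries a
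Poisson {\it growth clock} of rate $1$ and a Poisson {\it lightning
clock} of rate $\lambda\in[0,1]$, all independent. A site is {\it
struck} when its lightning clock rings.

We call $\eta$ a {\it forest fire process with lightning rate}
$\lambda$ if each path $t\mapsto\eta_t(x)$ is right-continuous with
left limits, the rings after any time $t$ are independent of the
history of $\eta$ and of the clocks up to time $t$, and almost surely,
for all $x$ and all $t>0$:
\begin{itemize}
\item[(a)] a site $x$ with $\eta_{t-}(x)=0$ becomes occupied at time
$t$ if and only if its growth clock rings at time $t$;
\item[(b)] a site $x$ with $\eta_{t-}(x)=1$ becomes vacant ({\it
burns}) at time $t$ if and only if $\C_{t-}(x)$ is infinite or
contains a site struck at time $t$.
\end{itemize}
The process is {\it invariant} if its joint law with the clocks is
invariant under the automorphisms of $G$.

By (b) a cluster burns as a whole, so the cluster of $x$ can only grow
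until $x$ burns. It follows that all clusters of $\eta_t$ are finite,
at every time $t$. Indeed, a site of an infinite cluster would stay
occupied for a short while by right-continuity, contrary to (b).

If $\lambda>0$, a cluster of size $k$ is struck at rate $\lambda k$ and
grows at rate at most $\Delta k$, so it burns after finitely many
steps. We then have the Drossel--Schwabl model \cite{DS}, which was
constructed on $\Z^d$ in \cite{DUR}. If $\lambda=0$, the model has no
parameter and only infinite clusters burn. Started from the empty
configuration, it is Bernoulli percolation until the time
$t_c=-\log(1-p_c)$, where $p_c$ is the critical point for site
percolation. {\it Does it exist beyond $t_c$?}

This question goes back to van den Berg and Brouwer \cite{BB}; see
also \cite[Section 1.1]{RT}, and \cite{ALD} for the related frozen
percolation. On $\Z^2$ the answer is negative \cite{KMS}, because the
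lattice needs a fixed amount of time to recover from the first fire.
This obstruction is absent on a large class of non-amenable graphs
\cite{AST} and in high dimensions \cite{ADKS}. However, those results,
like that of \cite{GRAF} on trees, concern a single fire. Processes
with repeated fires have been obtained where explicit computations are
possible: on a half-line with increasing growth rates \cite{BT}, in
the limit of complete graphs \cite{RT}, and on a tree of infinite
degree \cite{CR}. We are not aware of a published construction beyond
$t_c$ on any transitive graph of finite degree, even a regular tree.
Theorem~\ref{t_exist} below gives one on all non-amenable unimodular
transitive graphs.

We use a fact that also appears in Volkov's analysis of fires on
$\Z_+$ ignited at the origin \cite{VOL}. A fire erases the past of
every site that it reaches. Hence, given the fires, a site last reached
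$a$ units of time ago is vacant with probability $e^{-a}$. In
\cite{VOL} this yields a recursion for the times between burnouts. On a
general graph it makes the whole configuration a conditionally
independent percolation, as was observed for the complete graph in
\cite{CRY}. We combine this with a finite-size estimate resembling the argument in
\cite[Section 2]{VOL}, where uniqueness of the infinite cluster is used
to bound connection probabilities from below.

\medskip

Throughout this section $G$ is {\it unimodular} and {\it non-amenable};
see \cite{LP} for background. Unimodularity is the mass transport
principle
\begin{equation}\label{mtp}
 \E\sum_x F(o,x)=\E\sum_x F(x,o),
\end{equation}
valid for every random $F\ge0$ whose law is invariant under the
diagonal action of the automorphisms. It holds on every Cayley graph.
Non-amenability means that the transition matrix $Q$ of the simple
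random walk has norm $\rho<1$ on $\ell^2(V)$. We denote by
$X_0=o,X_1,\dots$ a simple random walk independent of everything else.
The positive constants $c,C$ depend only on $\Delta$ and $\rho$, and
may change from line to line.

We first define an approximation whose existence is obvious. Let
$\lambda\in(0,1]$ and $\delta\in(0,1/2]$, and call the multiples of
$\delta$ {\it grid times}. The {\it delayed model} starts from the
empty configuration, and its sites become occupied as in (a). Fires
occur only at grid times. At time $j\delta$ we burn every cluster that
contains a site struck during $((j-1)\delta,j\delta]$. An infinite
cluster almost surely contains such a site, so all clusters of
$\eta_{j\delta}$ are finite.

Let $D_0=V$. For $j\ge1$ let $D_j$ consist of the sites struck during
$((j-1)\delta,j\delta]$, the sites burnt at time $j\delta$, and the
neighbours of the burnt sites. The sites of $D_j$ are vacant at time
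$j\delta$, and we say that they are {\it reset} at that time. The {\it
age} $a_j(x)$ is the time elapsed at $j\delta$ since the last reset of
$x$.

\begin{lemma}\label{l_prod}
Given $D_1,\dots,D_j$, the variables $\eta_{j\delta}(x)$, $x\in V$, are
independent, and $x$ is vacant with probability $e^{-a_j(x)}$.
\end{lemma}
{\sl Proof.} We use induction, the case $j=0$ being trivial. Let
$\omega=\eta_{j\delta-}$, and let $Z$ be the set of sites struck during
$((j-1)\delta,j\delta]$. Given $D_1,\dots,D_{j-1}$, the states
$\omega(x)$ are independent of each other and of $Z$, and $x$ is vacant
with probability $e^{-a_{j-1}(x)-\delta}$.

Fix a finite set $W$. The set $D_j$ is a function of $(\omega,Z)$. If
it does not meet $W$, then it is unaffected by any change of $\omega$
on $W$, because a cluster is determined by the states of its sites and
of their neighbours. Thus the event $\{D_j\cap W=\emptyset\}$, and on
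this event the set $D_j$ itself, are determined by $Z$ and by $\omega$
outside $W$. Conditioning on them does not alter the law of $\omega$ on
$W$. Finally, $\eta_{j\delta}$ equals $\omega$ outside $D_j$ and
vanishes on $D_j$. \done

Let us call a pair $(p,\eta)$ a {\it mixed percolation} if its law is
invariant, the states $\eta(x)$ are independent given $p=(p_x)_{x\in
V}$ with $\P(\eta(x)=1\mid p)=p_x$, and all clusters of $\eta$ are
almost surely finite. By Lemma~\ref{l_prod}, the delayed model at a
grid time $J\delta$ is a mixed percolation with $p_x=1-e^{-a_J(x)}$.
This remains true if $J$ is random and independent of the clocks.

For convergence in law, we regard each path $t\mapsto\eta_t(x)$ as an
element of $L^1_{\rm loc}[0,\infty)$ and each clock as a point measure
with the vague topology, and we take the product topology. Consider
delayed models with parameters $\delta_k\to0$ and
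$\lambda_k\to\lambda$. Observe the $k$-th of them from a grid time
$S_k$ onwards, where $S_k$ may be random but is independent of the
clocks, and call the result $\eta^k$. Any limit in law of such a
sequence, together with its clocks, will be called a {\it limit process
with lightning rate} $\lambda$.

The proofs of the next three lemmas are postponed to
Section~\ref{s_proofs}.

\begin{lemma}\label{l_two}
Let $(p,\eta)$ be a mixed percolation and $K\ge1$. Let $\S_x$ be the
event that $x$ is vacant and has neighbours in two distinct clusters,
each of size at least $K$. Then for all $s\in(0,1]$
$$
 \P(\S_o,\ p_o\ge s)\le C(sK)^{-1/2}.
$$
\end{lemma}

\begin{lemma}\label{l_walk}
{\rm(i)} If $\eta$ is an invariant random configuration with finite
clusters, then $\P(X_n\in\C(o))\le\rho^n$.

{\rm(ii)} If $A$ is an invariant random set of sites and $n$ is even,
then $\P(o\in A,\,X_n\in A)\ge\P(o\in A)^2$.
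\end{lemma}

\begin{lemma}\label{l_lim}
Every sequence $\eta^k$ as above has a convergent subsequence. Each
limit is invariant and has a version whose paths are right-continuous
with left limits. If for almost every $t$ the clusters of $\eta_t$ are
almost surely finite, then the limit is a forest fire process with
lightning rate $\lambda$.
\end{lemma}

\begin{rema}
Lemma~\ref{l_two} is a version, in a random environment, of
Hutchcroft's two-ghost inequality \cite{HUT}, which builds on
\cite{AKN}. For critical Bernoulli percolation it was combined in
\cite{HUT} with the opening of a path, and in \cite{HH} with random
walk estimates. The next lemma follows that scheme. Lemma~\ref{l_walk}
is a standard use of mass transport.
\end{rema}

\begin{lemma}\label{l_key}
For a mixed percolation, even $n\ge2$, $s\in(0,1]$ and $K\ge1$,
\begin{equation}\label{key}
 \P(|\C(o)|\ge K)^2\le \P(X_n\in\C(o))+(n+1)\,\P(p_o<s)
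 +Cn\,s^{-n}K^{-1/2}.
\end{equation}
\end{lemma}
{\sl Proof.} Let $B$ be the event that $X_0$ and $X_n$ lie in distinct
clusters of size at least $K$, and that $p_{X_i}\ge s$ for $0\le i\le
n$. Apply Lemma~\ref{l_walk}(ii) to $A=\{x:|\C(x)|\ge K\}$. This gives
$$
 \P(|\C(o)|\ge K)^2\le\P(X_n\in\C(o))+(n+1)\P(p_o<s)+\P(B).
$$

Let $\omega^i$ be obtained from $\eta$ by making $X_0,\dots,X_i$
occupied. On $B$, the sites $X_0$ and $X_n$ are connected in
$\omega^{n-1}$ but not in $\omega^0=\eta$. If $i$ is the first index
for which they are connected, then $\omega^{i-1}\in\S_{X_i}$.

Given $p$ and the walk, $\omega^{i-1}$ has the law of $\eta$
conditioned on $X_0,\dots,X_{i-1}$ being occupied. When all
$p_{X_j}\ge s$, the conditioning event has probability at least $s^i$.
Therefore, by invariance,
$$
 \P(B)\le\sum_{i=1}^{n-1}s^{-i}\,\P(\S_{X_i},\,p_{X_i}\ge s)
 \le n s^{-(n-1)}\,\P(\S_o,\,p_o\ge s),
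$$
and it remains to use Lemma~\ref{l_two}. \done

The bound (\ref{key}) involves the fires only through $\P(p_o<s)$. On
average over time this probability is small, simply because a site must
grow again between two burnouts.

\begin{thm}\label{t_exist}
Let $G$ be a non-amenable unimodular transitive graph.
\begin{itemize}
\item[\rm(i)] Every limit process is an invariant forest fire process,
and for all $t\ge0$ and $K\ge1$ it satisfies
\begin{equation}\label{upper}
 \int_t^{t+1}\P(|\C_u(o)|\ge K)\rmd u\le Ce^{-c\sqrt{\log K}}.
\end{equation}
\item[\rm(ii)] For every $\lambda\in[0,1]$, and in particular for
$\lambda=0$, there is an invariant forest fire process started from the
empty configuration, and there is a stationary one. Both can be chosen
to be limit processes.
\item[\rm(iii)] Any sequence of limit processes whose lightning rates
tend to $0$ has a convergent subsequence, and each of its limits is a
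forest fire process with $\lambda=0$.
\end{itemize}
\end{thm}
{\sl Proof.} Consider a delayed model, and let $J\delta$ be uniformly
distributed over the grid times in $[t,t+1]$. There are at least
$1/(2\delta)$ of them.

The growth clock of a site rings between any two of its burnouts. So
the expected number of its burnouts in a time interval of length $\ell$
is at most $1+\ell$. Apart from time $0$, a reset of $o$ requires a
strike at $o$, or a burnout of $o$ or of a neighbour. Hence the
expected number of resets of $o$ during $[t-1,t+1]$ is at most $C$.

Let $s\le1/2$. If $p_o<s$, then $a_J(o)\le2s$, and one reset can be
responsible for this at no more than $2s/\delta+1$ grid times. Thus
\begin{equation}\label{young}
 \P(p_o<s)\le C(s+\delta).
\end{equation}
By (\ref{key}), (\ref{young}) and Lemma~\ref{l_walk}(i),
$$
 \P(|\C_{J\delta}(o)|\ge K)^2\le\rho^n+Cn(s+\delta)+Cn\,s^{-n}K^{-1/2}.
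$$
Take the largest even $n$ with $n^2\log(1/\rho)\le\frac14\log K$, and
put $s=\rho^n$. For large $K$ we have $n\ge2$, $s\le1/2$ and $s^{-n}\le
K^{1/4}$. The right-hand side is then at most
$$
 Cn(\rho^n+\delta+K^{-1/4})\le Ce^{-c\sqrt{\log K}}+Cn\delta .
$$

Between grid times, a cluster of size less than $K$ changes only when
one of at most $\Delta K$ growth clocks rings. Therefore
\begin{equation}\label{grid}
 \P(|\C_u(o)|\ge K)\le\P(|\C_{j\delta}(o)|\ge K)+\Delta K\delta,
 \qquad j\delta\le u<(j+1)\delta .
\end{equation}
These estimates are uniform in $t$ and $\lambda$, so they also hold for
the shifted models $\eta^k$. The event $\{|\C(o)|\ge K\}$ depends on
finitely many sites. Letting $k\to\infty$, we obtain (\ref{upper}) for
every limit process (for small $K$, by enlarging $C$). Now let
$K\to\infty$. We see that for almost every $u$ all clusters of $\eta_u$
are almost surely finite, and Lemma~\ref{l_lim} gives (i).

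For (ii), choose positive $\lambda_k\to\lambda$ and $\delta_k\to0$. If
$S_k=0$, each site is vacant until its growth clock first rings, so the
limit starts from the empty configuration. Next let $S_k$ be uniform
over the grid times in $[0,k]$. A further shift by a bounded multiple
of $\delta_k$ changes the law of $\eta^k$ by $O(1/k)$ in total
variation. Hence the limit is stationary.

For (iii), the topology of convergence in law is metrizable. We can
therefore approximate the $k$-th process within distance $1/k$ by a
shifted delayed model with $\delta_k\le1/k$ and with nearly the same
lightning rate. The claim now follows from Lemma~\ref{l_lim} and (i).
\done

\begin{rema}
For $\lambda=0$ and the empty initial configuration, no site burns
before $t_c$. On the other hand, $\P(o\text{ burns by time }t)>0$ for
every $t>t_c$, since otherwise $\eta_t$ would be a supercritical
Bernoulli percolation.
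\end{rema}

The next two theorems hold for all invariant forest fire processes,
however they are constructed. The first is a counterpart of
\cite[Theorem 3]{VOL}, which concerns ignition at a single site and
assumes that the infinite cluster is unique. It should also be compared
with the model on $\Z$, where the density of vacant sites is of order
$1/\log(1/\lambda)$ \cite{BJ}.

\begin{thm}\label{t_exp}
For every invariant forest fire process and all $t,T\ge0$,
$$
 \P\bigl(o\text{ does not burn during }(t,t+T]\bigr)
 \le\rho^{\lfloor T/2\rfloor}+e^{-T/8}.
$$
\end{thm}
{\sl Proof.} Let $n=\lfloor T/2\rfloor$ and $\sigma_{-1}=t$. For $0\le
i\le n$ let $\sigma_i$ be the first ring of the growth clock of $X_i$
after $\sigma_{i-1}$. Then $\sigma_n-t$ is a sum of $n+1$ independent
exponential variables, so
$$
 \P(\sigma_n>t+T)=\P({\rm Poisson}(T)\le n)\le e^{-T/8}.
$$
Suppose that $\sigma_n\le t+T$ and that $o$ does not burn during
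$(t,t+T]$. By induction on $i$, the site $X_i$ belongs to the cluster
of $o$ throughout $[\sigma_i,t+T]$. In particular $X_n\in\C_{t+T}(o)$.
By Lemma~\ref{l_walk}(i), this has probability at most $\rho^n$. \done

\begin{thm}\label{t_crit}
There are $T,c>0$, depending only on $\Delta$ and $\rho$, such that for
every invariant forest fire process, every $t\ge0$ and every integer
$K\ge1$ with $\lambda K\le c$,
\begin{equation}\label{lower}
 \int_t^{t+T}\P(|\C_u(o)|\ge K)\rmd u\ge\frac cK .
\end{equation}
In particular, a stationary limit process with $\lambda=0$ satisfies
$$
 \frac cK\le\P(|\C_0(o)|\ge K)\le Ce^{-c\sqrt{\log K}}
 \qquad\text{for all }K\ge1,
$$
so that its clusters are finite while $\E|\C_0(o)|=\infty$.
\end{thm}
{\sl Proof.} By Theorem~\ref{t_exp} we can choose $T$ so that, with
probability at least $1/2$, the site $o$ burns in each half of
$(t,t+T]$. Put $M=\Delta K+1$. Say that a vacant site $y$ is {\it
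pivotal} for $x$ if $|\C(x)|<M$, but occupying $y$ would make
$|\C(x)|\ge M$.

If $o$ burns twice, then by (b) one of two things happens after the
first burnout. Either the cluster of $o$ is struck while it has fewer
than $M$ sites, or the growth clock of a site pivotal for $o$ rings.
Counting the expected numbers of such rings, we get
$$
 \frac12\le\lambda MT+\int_t^{t+T}
 \E\#\{y:\ y\text{ is pivotal for }o\text{ in }\eta_u\}\rmd u .
$$
By (\ref{mtp}), the integrand equals the expected number of sites for
which $o$ is pivotal. Each such site is $o$ itself, or lies in a
cluster of size less than $M$ adjacent to $o$. So there are at most
$1+\Delta M$ of them. There are none unless some neighbour of $o$ has a
cluster of size at least $K$. Consequently
$$
 \frac12\le\lambda MT+\Delta(1+\Delta M)\int_t^{t+T}
 \P(|\C_u(o)|\ge K)\rmd u .
$$
If $\lambda K$ is small enough, then $\lambda MT\le1/4$ and
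(\ref{lower}) follows. The last statement combines (\ref{lower}) with
(\ref{upper}). \done

Rule (b) might allow a positive density of sites to burn at one fixed
time. This does not happen for the processes that we have constructed.

\begin{prop}\label{p_cont}
In a limit process, $\P(o\text{ burns at time }t)=0$ for every $t>0$.
Thus the density $r(t)=\P(\eta_t(o)=1)$ is continuous.
\end{prop}
{\sl Proof.} Let $r_k$ be the density in $\eta^k$. The expected number
of burnouts of $o$ in $\eta^k$ during $(u,v]$ is
\begin{equation}\label{count}
 r_k(u)-r_k(v)+\int_u^v(1-r_k(w))\rmd w\le r_k(u)-r_k(v)+v-u.
\end{equation}
In particular $r_k(u)-u$ is non-increasing, so $r_k\to r$ at all
continuity points of $r$.

Fix $s<\min(1/2,t/4)$ and an interval $[u_1,u_2]\subset(t-s,t)$.
Observe $\eta^k$ at a uniformly chosen grid time in $[u_1,u_2]$. Choose
continuity points $u\in(t-4s,t-3s)$ and $v\in(u_2,t)$ of $r$. For large
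$k$, the event $p_o<s$ requires that during $(u,v]$ either $o$ is
struck, or $o$ or one of its neighbours burns. By (\ref{count}),
$$
 \limsup_{k\to\infty}\P(p_o<s)\le
 m(s):=(\Delta+1)\sup_{t-4s\le u,v<t}|r(u)-r(v)|+Cs .
$$
Since $r$ has a left limit at $t$, we have $m(s)\to0$ as $s\to0$.

Apply (\ref{key}) and (\ref{grid}), let $k\to\infty$, and then shrink
$[u_1,u_2]$ to $t$ from the left. This gives
$$
 \P(|\C_{t-}(o)|\ge K)^2\le\rho^n+(n+1)m(s)+Cn\,s^{-n}K^{-1/2}.
$$
Let $K\to\infty$, then $s\to0$, then $n\to\infty$. We find that
$\C_{t-}(o)$ is almost surely finite. Almost surely no clock rings at
time $t$, so the state of $o$ does not change at that time. \done

Several questions are left open. We have not proved that the process
with $\lambda=0$ is unique in law, or that it is a function of the
clocks. We expect that (\ref{upper}) can be improved to a power of $K$,
but our argument does not give this. Non-unimodular graphs are not
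covered.

\section{Generalizations}

Non-amenability entered the proof of Theorem~\ref{t_exist} only through
Lemma~\ref{l_walk}(i). On other graphs, such as $\Z^d$, the same
argument identifies the only way in which a limit can fail to be a
forest fire process. We write $\C^k_u$ for the clusters of $\eta^k_u$.

\begin{prop}
Let $G$ be any infinite connected unimodular transitive graph of finite
degree, and let $\eta$ be the limit of $\eta^k$. Put
$$
 \kappa_n(t)=\limsup_{k\to\infty}\int_t^{t+1}
 \P(X_n\in\C^k_u(o))\rmd u .
$$
Then $\eta$ is a forest fire process if and only if $\kappa_n(t)\to0$
as $n\to\infty$, for every $t\ge0$.
\end{prop}
{\sl Proof.} Clusters only grow between grid times. Hence the average
of $\P(X_n\in\C^k_{j\delta_k}(o))$ over the grid times in $[t,t+1]$ is
at most $\kappa_n(t)+o(1)$. From (\ref{key}), (\ref{young}) and
(\ref{grid}), for even $n$ and $s\le1/2$,
$$
 \left(\int_t^{t+1}\P(|\C_u(o)|\ge K)\rmd u\right)^2
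 \le\kappa_n(t)+Cns+Cn\,s^{-n}K^{-1/2}.
$$
If $\kappa_n(t)\to0$, let $K\to\infty$, then $s\to0$, then
$n\to\infty$, and apply Lemma~\ref{l_lim}.

Conversely, for every $K$,
$$
 \kappa_n(t)\le\int_t^{t+1}\P(|\C_u(o)|\ge K)\rmd u+K\max_yQ^n(o,y).
$$
The last term tends to $0$ as $n\to\infty$, because $G$ is infinite and
connected. If $\eta$ is a forest fire process, its clusters are finite,
so the integral tends to $0$ as $K\to\infty$. \done

We do not know whether this condition holds on $\Z^d$ with $\lambda=0$
for any $d\ge3$.

The method also applies to finite graphs with $N$ sites, in the regime
$1/N\ll\lambda\ll1$ which R\'ath and T\'oth \cite{RT} analysed on the
complete graph. On a finite graph, rules (a) and (b) define a finite
Markov chain.

\begin{thm}
Let $G$ be a connected $\Delta$-regular graph with $N$ sites, not
necessarily transitive. Suppose that all eigenvalues of $Q$ other than
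$1$ have modulus at most $\rho\in(0,1)$. Choose $o$ uniformly, let
$\lambda\in(0,1]$, and start the chain from the empty configuration or
from its stationary law. Then for all $t\ge0$ and $K\ge1$
$$
 \int_t^{t+1}\P(|\C_u(o)|\ge K)\rmd u
 \le Ce^{-c\sqrt{\log K}}+C(\lambda N)^{-1/2}.
$$
Moreover, (\ref{lower}) holds whenever $\lambda K\le c$ and $\lambda
N\ge C$.
\end{thm}
{\sl Proof.} With $o$ uniform, (\ref{mtp}) holds without any invariance
assumption, and each $X_i$ is uniform. Hence Lemmas~\ref{l_prod},
\ref{l_two}, \ref{l_walk}(ii) and \ref{l_key} are unchanged. For a set
$W$ of sites we now have
$$
 \langle1_W,Q^n1_W\rangle\le\rho^n|W|+|W|^2/N,
$$
so the bound in Lemma~\ref{l_walk}(i) becomes $\rho^n+\E|\C(o)|/N$. The
site $o$ burns at rate $\lambda|\C_u(o)|$, and it burns at most twice
on average in a unit of time. Therefore
\begin{equation}\label{mean}
 \frac1N\int_t^{t+1}\E|\C_u(o)|\rmd u\le\frac2{\lambda N}.
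\end{equation}
On a finite graph the delayed model converges to the chain as
$\delta\to0$. The proof of (\ref{upper}), with the extra term
(\ref{mean}), gives the first claim for the empty initial
configuration.

Next repeat the proof of Theorem~\ref{t_exp}, averaging the final
observation time over $[t+T,t+T+1]$. By (\ref{mean}), the probability
that $o$ does not burn during $(t,t+T+1]$ is at most
$$
 \rho^{\lfloor T/2\rfloor}+e^{-T/8}+2/(\lambda N).
$$
This is all that the proof of Theorem~\ref{t_crit} needs. The
stationary case follows by letting $t\to\infty$. \done

\section{Proofs of the technical results}\label{s_proofs}

{\sl Proof of Lemma~\ref{l_two}.} Put
$$
 \xi_x=1_{\{p_x\ge s\}}\frac{\eta(x)-p_x}{p_x},\qquad
 f(k)=\min(1,k/K).
$$
For a non-empty cluster $\C$, let $\bar\C$ be its union with its outer
boundary, and let $H(\C)=\sum_{x\in\bar\C}\xi_x$. Set $H(\emptyset)=0$.

For every cluster $\C$, let each $x\in\bar\C$ send the mass
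$\xi_xf(|\C|)/|\C|$ to each site of $\C$. The total absolute mass sent
by one site is at most $\Delta/s$, so (\ref{mtp}) applies to this
signed transport. The site $o$ receives
$H(\C(o))/\max(K,|\C(o)|)$.

To compute the mass sent by $o$, condition on $p$ and on the states of
all other sites. Let $k_1,\dots,k_m$ be the sizes of the distinct
clusters adjacent to $o$ when $o$ is made vacant. The conditional
expectation of the mass sent is
$$
 1_{\{p_o\ge s\}}(1-p_o)
 \Bigl[f\Bigl(1+\sum_ik_i\Bigr)-\sum_if(k_i)\Bigr].
$$
By subadditivity of $f$, the bracket is always at most $1/K$. It is at
most $-1$ if two of the $k_i$ are at least $K$. Since $1-p_o$ is the
conditional probability that $o$ is vacant, we obtain
\begin{equation}\label{akn}
 \P(\S_o,\,p_o\ge s)\le\frac1K+\E\frac{|H(\C(o))|}{\max(K,|\C(o)|)} .
\end{equation}

Explore the cluster of $o$ one site at a time, starting with $o$ and
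stopping at once if $o$ is vacant. Let $M_j$ be the sum of $\xi_x$ over
the first $j$ revealed sites, kept constant after the exploration ends.
Given $p$, this is a martingale whose increments have conditional
variance at most $1/s$. By Doob's inequality,
$$
 \E\max_{j\le\ell}|M_j|\le2\sqrt{\ell/s}.
$$
If $o$ is occupied, the exploration ends after at most
$(\Delta+1)|\C(o)|$ steps, with final value $H(\C(o))$. We split
according to the least $i\ge0$ with $|\C(o)|\le2^iK$, for which
$\max(K,|\C(o)|)\ge2^{i-1}K$. The expectation in (\ref{akn}) is thus at
most
$$
 \sum_{i\ge0}\frac{2\sqrt{(\Delta+1)2^iK/s}}{2^{i-1}K}
 \le14\sqrt{\frac{\Delta+1}{sK}} .
$$
Since $1/K\le(sK)^{-1/2}$, the lemma follows. \done

{\sl Proof of Lemma~\ref{l_walk}.} Write $Q^n(x,W)=\sum_{y\in
W}Q^n(x,y)$. For (i), let each occupied site $x$ send
$Q^n(x,\C(x))/|\C(x)|$ to every site of its cluster. The expected mass
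sent by $o$ is $\P(X_n\in\C(o))$. If $o$ is occupied, it receives
$$
 \frac{\langle1_{\C(o)},Q^n1_{\C(o)}\rangle}{|\C(o)|}\le\rho^n,
$$
and otherwise it receives nothing.

For (ii), write $n=2m$, and let $x$ send $1_A(x)Q^m(x,y)Q^m(y,A)$ to
$y$. As $Q$ is symmetric, (\ref{mtp}) gives
$$
 \P(o\in A,\,X_n\in A)=\E\bigl[Q^m(o,A)^2\bigr]
 \ge\bigl(\E Q^m(o,A)\bigr)^2=\P(o\in A)^2 .
$$
\done

{\sl Proof of Lemma~\ref{l_lim}.} The number of jumps of $\eta^k(x)$ in
a bounded time interval is at most one plus twice the number of rings
of the growth clock of $x$ in that interval. This gives tightness. It
also shows that in a limit each path has a right-continuous
$\{0,1\}$-valued version with locally finitely many jumps.

The limiting clocks are independent Poisson processes of rates $1$ and
$\lambda$. Invariance passes to the limit. So does the independence
between the rings after time $t$ and the history before time $t$; by
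right-continuity we may include time $t$ in that history. It remains to
check (a) and (b).

Assume that the clusters are almost surely finite at almost every time.
The indicator that $\eta_{t-}$ has an infinite cluster is predictable,
and it vanishes for almost every $t$. By the compensation formula for
Poisson processes, almost surely
\begin{equation}\label{ring}
 \text{whenever a clock rings at time $t$, all clusters of $\eta_{t-}$
 are finite.}
\end{equation}
Also, almost surely no two clocks ring at the same time.

By Skorokhod's representation theorem we may suppose that the
convergence is almost sure. Fix a realization. Passing to a
subsequence, we find a set $\T$ of times, of full measure, such that
for $u\in\T$ the clusters of $\eta_u$ are finite and
$\eta^k_u(x)\to\eta_u(x)$ for every $x$. The ring times of each clock
converge as well. Fix a site $x$ and a time $t>0$.

{\it Case 1: $\C_{t-}(x)$ is finite, possibly empty.} Let $\omega$ be
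the configuration $\eta_{t-}$, except that if a growth clock rings at
time $t$, its site is made occupied. By (\ref{ring}), the cluster $\C$
of $x$ in $\omega$ is finite. Let $W$ consist of $x$, of $\C$ and of
the outer boundary of $\C$.

Choose $t_1<t<t_2$ in $\T$ so close to $t$ that $\eta$ is constant on
$W$ during $[t_1,t)$ and during $[t,t_2]$, and that no clock of $W$
rings in a neighbourhood of $[t_1,t_2]$, except possibly at $t$. For
large $k$, the process $\eta^k$ agrees with $\eta$ on $W$ at times
$t_1$ and $t_2$. Moreover, its clocks in $W$ ring at most once during
$[t_1-\delta_k,t_2]$, this being the ring which converges to the one at
$t$, if there is one.

The sites of $W\setminus\C$ then stay vacant in $\eta^k$ throughout
$[t_1,t_2]$, so no fire enters $\C$ from outside. If the ring is a
growth ring, it makes its site occupied. If it is a strike in $\C$, it
burns $\C$ at the next grid time, which comes before $t_2$. Nothing
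else happens in $W$. Hence $\eta_t(x)=\eta^k_{t_2}(x)$ is the value
prescribed by (a) and (b).

{\it Case 2: $\C_{t-}(x)$ is infinite.} We must show that $x$ burns at
time $t$. Suppose that it does not. By (\ref{ring}) no clock rings at
$t$. So we can choose $t_0<t<t_2$ in $\T$ such that $x$ is occupied
throughout $[t_0,t_2]$ and its growth clock does not ring in a
neighbourhood of this interval. For large $k$, the site $x$ is occupied
in $\eta^k_{t_2}$ and its growth clock does not ring during
$[t_0,t_2]$. Thus $x$ does not burn in $\eta^k$ during $[t_0,t_2]$.

Take any $y\in\C_{t-}(x)$, and a finite path from $x$ to $y$ which is
occupied in $\eta_{t-}$. This path is occupied in $\eta_{t_1}$ for some
$t_1\in\T\cap[t_0,t)$, and hence in $\eta^k_{t_1}$ for large $k$. Since
$x$ does not burn, the path is still occupied in $\eta^k_{t_2}$, and
therefore in $\eta_{t_2}$. It follows that $\C_{t_2}(x)$ contains the
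infinite set $\C_{t-}(x)$. This contradicts $t_2\in\T$. \done

\end{document}
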